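\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bk}{\beta_{\mathrm{BKT}}}

\title{Long-range order for the planar XY model in an arbitrarily weak even crystal field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the XY model on the square lattice with a crystal field $\eps\cos(p\theta)$, where $p$ is even. Jos\'e, Kadanoff, Kirkpatrick and Nelson predicted in 1977 that every $\eps>0$ produces long-range order once the decay exponent $\eta$ of the unperturbed model is below $4/p^2$. We prove that the $\Z_p$ symmetry is spontaneously broken at all temperatures below this threshold, and that it is broken completely when $p$ is a power of two. Combined with the recent determination of the critical exponent $\eta=1/4$, this shows that an arbitrarily weak fourfold anisotropy magnetizes the model at every temperature below the Berezinskii--Kosterlitz--Thouless (BKT) temperature. We also show that the fourfold critical line ends at the BKT point, and we bound the order parameter from below by the predicted power of $\eps$. The proof combines Cauchy--Schwarz inequalities for Ginibre's duplicated spins with a multiscale differential inequality.
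\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the instability of the massless phase of the planar XY model under a weak $p$-fold anisotropy. Renormalization group theory locates this instability exactly, in terms of the exponent of the unperturbed two-point function \cite{JKKN77}. For every even $p$ we prove that symmetry breaking does occur on the predicted side of that threshold. The main example is $p=4$, the anisotropy of a square crystal. There the threshold coincides with the BKT transition, so any loss in the constant would leave part of the massless phase uncovered. No expansion or scaling limit enters our criterion. Its only input is a lower bound on one two-point function.

\subsection{Overview}
The XY model on $\Z^2$ is never spontaneously magnetized \cite{MW66}. Berezinskii \cite{Ber71} and Kosterlitz and Thouless \cite{KT73} predicted that it nevertheless has a low-temperature phase in which correlations decay like $|x|^{-\eta(\beta)}$. Fr\"ohlich and Spencer \cite{FS81} proved power-law lower bounds at low temperature, with an exponent tending to zero as $\beta\to\infty$. Van Engelenburg and Lis \cite{EL23} showed that there is a single threshold $\bk$, with exponential decay below it and $\eta\le1$ at and above it. The value $\eta(\bk)=1/4$ was obtained in a recent preprint \cite{OAI26}.

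In a crystal, the rotation symmetry is reduced to $\Z_p$ by a term $\eps\sum_z\cos(p\theta_z)$. Jos\'e, Kadanoff, Kirkpatrick and Nelson \cite{JKKN77} observed that in the spin-wave picture $\cos(k\theta)$ has scaling dimension $k^2\eta/2$. The crystal field is therefore relevant when
\begin{equation}\label{eqJKKN}
\eta<4/p^2,
\end{equation}
and it should then order the system beyond a length of order $\eps^{-2/(4-p^2\eta)}$. For $p\le4$ this removes the whole massless phase. For $p\ge5$ a massless phase with $4/p^2\le\eta\le1/4$ should survive. See \cite{EPS79} for the same picture in clock models, and \cite{PDD26} for a recent account.

The rigorous ordering results that we know of are low-temperature results. They rest on comparison with the Ising model \cite{KPV76}, on reflection positivity \cite{FL78}, or, for clock models, on a Peierls argument \cite{OCN12}. On the massless side, \cite{FS81} established an intermediate phase for clock models with large $p$. None of these arguments detects \eqref{eqJKKN}. The difficulty is that, as $\eps\downarrow0$, order sets in only at a diverging length, where the crystal field is no longer a small perturbation.

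We work instead with correlation inequalities. Our starting point is the positive semidefinite form behind Ginibre's inequality \cite{Gin70}. Related refinements of that inequality are due to Dunlop and Newman \cite{DN75} and to Messager, Miracle-Sol\'e and Pfister \cite{MMP78}. Lemma \ref{lemCS} below is a rotator version of an inequality of Lebowitz \cite{Leb77} for Ising spins. The idea of summing such an inequality along paths comes from the work of Lebowitz and Pfister \cite{LP81} on surface tension. Deriving order from a differential inequality for the magnetization follows the pattern of \cite{ABF87,DT16}.

Section \ref{secpre} contains the correlation inequalities. The ordering criterion is proved in Section \ref{secorder} and applied to the BKT phase in Section \ref{secBKT}. Appendix I states the results on the pure XY model that we quote. Appendix II contains a complementary high-temperature bound, which uses different methods.

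\subsection{Main results}
Let $\beta>0$ and $\eps\ge0$. For finite $\Lambda\subset\Z^2$, the model with free boundary condition is the probability measure on $(\mathbb R/2\pi\Z)^\Lambda$ with density proportional to
\[
\exp\Big(\beta\sum_{\{z,w\}}\cos(\theta_z-\theta_w)+\eps\sum_{z\in\Lambda}\cos(p\theta_z)\Big),
\]
where the first sum is over nearest-neighbor pairs in $\Lambda$. For the plus boundary condition we also include the edges from $\Lambda$ to $\Lambda^c$ and set $\theta=0$ on $\Lambda^c$. A rotation by $\pi/p$ changes the sign of $\eps$, so assuming $\eps\ge0$ loses nothing. By Ginibre's inequality, both measures converge along $\Lambda_N=[-N,N]^2\cap\Z^2$ to Gibbs states $\langle\cdot\rangle^f_{\beta,\eps}$ and $\langle\cdot\rangle^+_{\beta,\eps}$. Define
\[
G_{\beta,\eps}(n)=\langle\cos(\theta_0-\theta_{ne_1})\rangle^f_{\beta,\eps},\qquad
\eta(\beta,\eps)=\limsup_{n\to\infty}\frac{-\log G_{\beta,\eps}(n)}{\log n},
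\]
and $m_k(\beta,\eps)=\langle\cos(k\theta_0)\rangle^+_{\beta,\eps}$. We abbreviate $\eta(\beta)=\eta(\beta,0)$. Throughout,
\[
p=2^jq\quad\text{with $j\ge1$ and $q$ odd.}
\]
Our basic result is the following criterion.

\begin{theorem}\label{thm1}
Let $\beta_0>0$ and $\eps_0\ge0$ satisfy $\eta(\beta_0,\eps_0)<4/p^2$. Then
\[
m_q(\beta,\eps)>0\qquad\text{for all }\beta>\beta_0\text{ and }\eps>\eps_0 .
\]
In particular, there are at least $2^j$ distinct Gibbs states at $(\beta,\eps)$. If $p$ is a power of two, the spontaneous magnetization $m_1(\beta,\eps)$ is positive.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} gives $\eta(\beta,\eps)\ge4/p^2$ at every interior point of the region $\{m_q=0\}$. This is the predicted lower bound on the exponent in the intermediate phase.
\end{remark}

For the pure XY model, equality can be allowed in the hypothesis.

\begin{corollary}\label{cor1}
If $\eta(\beta_0)\le4/p^2$, then $m_q(\beta,\eps)>0$ for all $\beta>\beta_0$ and all $\eps>0$.
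\end{corollary}

Let $\beta_c(\eps)=\inf\{\beta:m_1(\beta,\eps)>0\}$.

\begin{theorem}\label{thm2}
Let $p=2$ or $p=4$. Then $m_1(\beta,\eps)>0$ for every $\beta>\bk$ and every $\eps>0$. Moreover,
\[
\lim_{\eps\downarrow0}\beta_c(\eps)=\bk .
\]
\end{theorem}

The preprint \cite{OAI26} is used only for the case $p=4$ of this theorem. Our last result bounds the order parameter for small $\eps$.

\begin{theorem}\label{thm3}
Let $\eta_0=\eta(\beta_0)<4/p^2$ and $\beta>\beta_0$. For every $\delta>0$ there is $c>0$ such that
\[
m_{p/2}(\beta,\eps)\ge c\,\eps^{\frac{p^2\eta_0}{4(4-p^2\eta_0)}+\delta}\qquad\text{for all }\eps\in(0,1].
\]
\end{theorem}

This is the power obtained by evaluating a field of dimension $p^2\eta_0/8$ at the length $\eps^{-2/(4-p^2\eta_0)}$.

\begin{remark}
Parts of the prediction of \cite{JKKN77} are not settled here. Our method does not apply to odd $p$. When $q>1$, it does not show that the remaining $\Z_q$ symmetry is broken: for $p=6$ we obtain $m_3>0$ but not $m_1>0$. We do not treat the threshold temperature itself, and for $p\ge6$ we do not prove that order is absent when $\eta>4/p^2$ and $\eps$ is small.
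\end{remark}

\subsection{Description of the proof of long-range order}
Put $X_z=\cos(p\theta_z/2)$. We work on a large torus with a small auxiliary field, and we raise $\beta$ and $\eps$ together with a parameter $t$. Let $\mu=\langle X_0\rangle$ and $c(z)=\Cov(X_0,X_z)$. For neighbors $z,w$, Lemma \ref{lemCS} gives
\[
\mu\,|c(z)-c(w)|\le\Big[\Cov\big(X_0,\cos\tfrac p2(\theta_z+\theta_w)\big)\,\Cov\big(X_0,\cos\tfrac p2(\theta_z-\theta_w)\big)\Big]^{1/2}.
\]
Both cosines on the right are invariant under $\Z_p$. This is where the parity of $p$ is used. Up to logarithmic losses, the two covariances are bounded by covariances with terms of the Hamiltonian, and these sum to a multiple of $d\mu/dt$. So $d\log\mu/dt$ essentially dominates the total variation of $c$.

In two dimensions, a function of size $s^{-\lambda}$ on a segment of length $s$ and of negligible mean has total variation at least of order $s^{1-\lambda}$. For $c$ we may take $\lambda$ close to $p^2\eta/4$, and $s$ as large as a multiple of $\mu^{-2/\lambda}$. Under \eqref{eqJKKN} we have $\lambda<1$. It follows that some positive power of $\mu$ grows at a fixed rate while $\mu$ is small, however weak the auxiliary field is. Thus $X$ is ordered.

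If $p/2$ is even, we repeat the argument with $\cos(p\theta/4)$, and so on. At these later stages one of the two cosines is no longer invariant. Its covariance is controlled by the order already established. The exponent we can afford is halved at each stage, but the exponent of the observable is divided by four.

\section{Preliminary definitions and results}\label{secpre}
\subsection{Duplicated spins}
Let $V$ be a finite set and $B\subset\Z^V$ a finite set of vectors with couplings $J_b\ge0$. Let $\langle\cdot\rangle$ be the measure with density proportional to $\exp(\sum_bJ_b\cos(b\cdot\theta))$. For $u\in\Z^V$ we write $\cos u$ and $\sin u$ for the functions $\cos(u\cdot\theta)$ and $\sin(u\cdot\theta)$, and we put $f(u)=\langle\cos u\rangle$. By symmetry, $\langle\sin u\rangle=0$.

Let $\nu$ be the probability measure on pairs $(\varphi,\psi)$ of configurations with density proportional to
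\[
\exp\Big(2\sum_bJ_b\cos(b\cdot\varphi)\cos(b\cdot\psi)\Big).
\]
The map $(\varphi,\psi)\mapsto(\theta,\theta')=(\varphi+\psi,\varphi-\psi)$ preserves Haar measure. Hence, under $\nu$, the configurations $\theta$ and $\theta'$ are independent samples of $\langle\cdot\rangle$. For bounded real functions $F,F'$, set
\[
(F,F')=E_\nu[F(\varphi)F'(\psi)],\qquad\|F\|^2=(F,F).
\]
Expanding the exponential writes $(F,F)$ as a sum of squares. So this symmetric form is positive semidefinite, and it satisfies the Cauchy--Schwarz inequality.

The addition formulas give
\begin{align}
2\cos((u+v)\cdot\varphi)\cos((u-v)\cdot\psi)&=\cos(u\cdot\theta+v\cdot\theta')+\cos(u\cdot\theta'+v\cdot\theta),\notag\\
\cos(u\cdot\theta)-\cos(u\cdot\theta')&=-2\sin(u\cdot\varphi)\sin(u\cdot\psi).\label{eqdiff}
\end{align}
Taking expectations, we obtain
\begin{equation}\label{eqform}
(\cos(u+v),\cos(u-v))=f(u)f(v),\qquad\Cov(\cos a,\cos u)=2\|\sin a\,\sin u\|^2 .
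\end{equation}
In particular $f(u)=\|\cos u\|^2\ge0$, and $f(u)$ is nondecreasing in every coupling. These are Ginibre's inequalities \cite{Gin70}.

\subsection{Basic inequalities}
Fix $a\in\Z^V$ and write $D(u)=\Cov(\cos a,\cos u)\ge0$. The first lemma is the counterpart of an inequality of Regev and Stephens-Davidowitz \cite{RSD17} for Gaussian weights on lattices.

\begin{lemma}\label{lempower}
For every $u$ and every integer $k\ge1$, $f(ku)\ge f(u)^{k^2}$.
\end{lemma}
\begin{proof}
We may assume $f(u)>0$. By \eqref{eqform} and Cauchy--Schwarz,
\[
f((l+1)u)\,f((l-1)u)\ge f(lu)^2f(u)^2 .
\]
By induction on $l\ge0$, $f(lu)>0$ and $f((l+1)u)/f(lu)\ge f(u)^{2l+1}$. Multiply these bounds over $l<k$.
\end{proof}

\begin{lemma}\label{lemCS}
For all $u,v\in\Z^V$,
\[
|f(v)D(u)-f(u)D(v)|\le\sqrt{D(u+v)\,D(u-v)} .
\]
\end{lemma}
\begin{proof}
Let $s_\pm=\sin(u\pm v)$ and
\[
\Delta=\cos(u\cdot\theta)\cos(v\cdot\theta')-\cos(v\cdot\theta)\cos(u\cdot\theta').
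\]
The addition formulas give $\Delta=-s_+(\varphi)s_-(\psi)-s_-(\varphi)s_+(\psi)$. We compute the expectation of $(\cos(a\cdot\theta)-\cos(a\cdot\theta'))\Delta$ in two ways. By independence of $\theta$ and $\theta'$, it equals $2[f(v)D(u)-f(u)D(v)]$. By \eqref{eqdiff}, it equals $4(s_+\sin a,\,s_-\sin a)$. Now apply Cauchy--Schwarz and \eqref{eqform}.
\end{proof}

The next lemma says that multiplication by a term of the Hamiltonian is nearly a bounded operation for $\|\cdot\|$.

\begin{lemma}\label{lemmult}
Let $b\in B$, $|F|\le1$ and $n\ge1$. Then
\[
2J_b\,\|F\cos b\|^2\le n\|F\|^2+e^{4J_b}2^{-n}.
\]
\end{lemma}
\begin{proof}
Consider the entire function
\[
g(x)=E_\nu\big[F(\varphi)F(\psi)\exp\big(2(x-1)J_b\cos(b\cdot\varphi)\cos(b\cdot\psi)\big)\big]=\sum_{l\ge0}g_lx^l .
\]
In the integrand, including the density of $\nu$, the coupling $J_b$ has been replaced by $xJ_b$. Expanding all exponentials shows that each $g_l$ is a sum of squares, so $g_l\ge0$. We have $g(1)=\|F\|^2$, $g'(1)=2J_b\|F\cos b\|^2$ and $g(3)\le e^{4J_b}$. Since $l\le(3/2)^l$,
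\[
g'(1)=\sum_llg_l\le n\sum_{l\le n}g_l+2^{-n}\sum_{l>n}3^lg_l\le n\,g(1)+2^{-n}g(3).\qedhere
\]
\end{proof}

\section{Long-range order}\label{secorder}
\subsection{The order parameters on a torus}
Fix $\beta_0,\eps_0,\beta,\eps$ as in Theorem \ref{thm1}. Put $k_i=p/2^i$ for $0\le i\le j$. Let $L\ge4$ be a power of two and let $h\in(0,1]$. For $t\in[0,1]$, let $\langle\cdot\rangle_t$ be the measure on the torus $(\Z/L\Z)^2$ with density proportional to
\[
\exp\Big(\beta_t\sum_{\{z,w\}}\cos(\theta_z-\theta_w)+\eps_t\sum_z\cos(p\theta_z)+h(1+t)\sum_{i=1}^j\sum_z\cos(k_i\theta_z)\Big),
\]
where
\[
\beta_t=\beta_0+t(\beta-\beta_0),\qquad\eps_t=\eps_0+\tfrac12(1+t)(\eps-\eps_0)\ge\eps/2 .
\]
This measure is translation invariant and is of the type considered in Section \ref{secpre}. The functions $\mu_i(t)=\langle\cos(k_i\theta_0)\rangle_t$ are nondecreasing.

\begin{proposition}\label{propmain}
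There are $\rho_1,\dots,\rho_j>0$, independent of $h$ and $L$, with the following property. For every $h\in(0,1]$ and all $L\ge L_0(h)$,
\[
\mu_i(t)\ge\rho_i\qquad\text{for }1\le i\le j\text{ and }t\ge i/j .
\]
\end{proposition}

We prove the bounds one at a time. Fix $I\in\{1,\dots,j\}$, and suppose that they are known for $i<I$. We consider $t\in[(I-1)/j,I/j]$ and $L\ge1/h$ large enough for those bounds to hold. Write
\[
k=k_I,\qquad\mu=\mu_I,\qquad D(u)=\Cov_t(\cos(k\theta_0),\cos u).
\]
Let $\delta_z$ be the unit vector at the site $z$. Orient each edge as $e=(z,w)$ with $w=z+e_1$ or $w=z+e_2$, and put $b_e=\delta_w-\delta_z$. Then
\begin{equation}\label{eqder}
\mu'=(\beta-\beta_0)\sum_eD(b_e)+\frac{\eps-\eps_0}2\sum_zD(p\delta_z)+h\sum_{i=1}^j\sum_zD(k_i\delta_z),
\end{equation}
and every term is nonnegative.

All scales $r,r',s$ below are powers of two between $2$ and $L$. Let $Q_r=\{0,\dots,r-1\}^2$, and let $\Av_r$ denote the average over the $2r^2$ edges $e=(z,w)$ with $z\in Q_r$. For a function of $z$ alone, this is its average over $Q_r$. We fix a scale $s$ and set
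\[
\Gamma=\mu'(t)+s^{-10}.
\]
Constants $C,c,c_1,\dots$ may depend on $p$, on $\beta_0,\eps_0,\beta,\eps$, on the $\rho_i$ with $i<I$, and on the exponents and integers $\alpha,\alpha'$ in the statements. They never depend on $h,L,t,r$ or $s$.

We need three lemmas. The first controls the vectors of total charge $0$ or $p$ supported on one edge.

\begin{lemma}\label{lemneutral}
For every $\alpha\in\Z$, $\gamma<2$ and $r\ge s$,
\begin{align}
\Av_rD(\alpha b_e)&\le C\,\Gamma r^{-\gamma},\label{eqzero}\\
\Av_rD(p\delta_z+\alpha b_e)&\le C\,\Gamma r^{-\gamma}.\label{eqp}
\end{align}
If $\eps_0=0$ and $\eps\le1$, the constant in \eqref{eqzero} can be chosen independent of $\eps$, and the one in \eqref{eqp} at most a multiple of $1/\eps$.
\end{lemma}
\begin{proof}
Write $a=k\delta_0$ and $b=b_e$. Since $\beta_0\le\beta_t\le\beta$, repeated use of Lemma \ref{lemmult} gives
\begin{equation}\label{eqpoly}
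\|F\,P(\cos b)\|^2\le C_P\,n^{\deg P}\big(\|F\|^2+2^{-n}\big)
\end{equation}
for every polynomial $P$, every $|F|\le1$ and every $n\ge1$. The function $\sin(\alpha b)$ is $\sin b$ times a polynomial in $\cos b$ of degree less than $|\alpha|$. Taking $F=\sin a\sin b$ and using \eqref{eqform}, we get
\[
D(\alpha b)\le Cn^{|\alpha|}\big(D(b)+2^{-n}\big).
\]
Next,
\[
\sin(p\delta_z+\alpha b)=\sin(p\delta_z)\cos(\alpha b)+\cos(p\delta_z)\sin(\alpha b).
\]
After multiplying by $\sin a$, we bound the first term by \eqref{eqpoly} with $F=\sin a\sin(p\delta_z)$. For the second term we use Lemma \ref{lemmult} for the vector $p\delta_z$, whose coupling is $\eps_t$, with $F=\sin a\sin(\alpha b)$. This gives
\[
D(p\delta_z+\alpha b)\le Cn^{|\alpha|+1}\Big(D(p\delta_z)+2^{-n}+\frac{e^{4\eps}}{\eps}\big(D(b)+2^{-n}\big)\Big),
\]
with $C$ independent of $\eps$.

Now take $n=12\log_2r$ and average. By \eqref{eqder},
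\[
\Av_rD(b_e)\le\frac{\mu'}{(\beta-\beta_0)r^2},\qquad\Av_rD(p\delta_z)\le\frac{2\mu'}{(\eps-\eps_0)r^2}.
\]
Also $2^{-n}=r^{-12}\le s^{-10}r^{-2}$. The powers of $\log r$ are absorbed because $\gamma<2$.
\end{proof}

The second lemma is a Poincar\'e inequality. For a function $g$ on the torus, write $\nabla_eg=g(w)-g(z)$ and
\[
\Av^{\mathrm{ax}}_rg=\frac1r\sum_{n=0}^{r-1}g(ne_1).
\]

\begin{lemma}\label{lemP}
Both $\Av_rg$ and $\Av^{\mathrm{ax}}_rg$ are at most
\[
\Av_Lg+4\sum_{r\le r'\le L}r'\Av_{r'}|\nabla_eg| .
\]
\end{lemma}
\begin{proof}
The square $Q_{r'}$ is the union of four translates of $Q_{r'/2}$. Join each point of $Q_{r'/2}$ to its image in one such translate by a horizontal segment followed by a vertical one. Each edge is used at most $r'/2$ times. Hence
\[
|\Av_{r'/2}g-\Av_{r'}g|\le4r'\Av_{r'}|\nabla_eg|.
\]
Joining each point of $Q_r$ vertically to the bottom row gives, in the same way, $|\Av^{\mathrm{ax}}_rg-\Av_rg|\le2r\Av_r|\nabla_eg|$. Sum these bounds.
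\end{proof}

The third lemma passes from charge $p$ down to charge $k$.

\begin{lemma}\label{lemdown}
Let $c_i(z)=D(k_i\delta_z)$. For every $\gamma\in(0,2^{1-I})$,
\begin{equation}\label{equpper}
\mu\,\Av^{\mathrm{ax}}_sc_I\le C\,\Gamma s^{-\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Let $(\mathrm P_i)$ be the following statement: for every $\alpha\in\Z$ and $\gamma<2^{1-i}$,
\[
\Av_rD(k_i\delta_z+\alpha b_e)\le C\,\Gamma r^{-\gamma}\qquad\text{for all }r\ge s .
\]
Then $(\mathrm P_0)$ is \eqref{eqp}. Let $1\le i\le I$, assume $(\mathrm P_{i-1})$, and fix $\gamma\in(0,2^{1-i})$. The number $1+\gamma$ is smaller than the mean of $2$ and $2^{2-i}$. So \eqref{eqzero}, $(\mathrm P_{i-1})$ and Cauchy--Schwarz for $\Av_r$ give
\begin{equation}\label{eqmean}
\Av_r\sqrt{D(\alpha b_e)\,D(k_{i-1}\delta_z+\alpha'b_e)}\le C\,\Gamma r^{-1-\gamma}\qquad(\alpha,\alpha'\in\Z,\ r\ge s).
\end{equation}

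Apply Lemma \ref{lemCS} with $u=k_i\delta_w$ and $v=k_i\delta_z$. Here $f(u)=f(v)=\mu_i$, $u-v=k_ib_e$ and $u+v=k_{i-1}\delta_z+k_ib_e$. By \eqref{eqmean},
\[
\mu_i\Av_r|\nabla_ec_i|\le C\,\Gamma r^{-1-\gamma}.
\]
The last sum in \eqref{eqder} shows that
\[
\Av_Lc_i\le\frac{\mu'}{hL^2}\le\frac\Gamma L\le\Gamma r^{-\gamma},
\]
because $L\ge1/h$ and $\gamma\le1$. Lemma \ref{lemP} now yields
\begin{equation}\label{eqci}
\mu_i\Av_rc_i\le C\,\Gamma r^{-\gamma},\qquad\mu_i\Av^{\mathrm{ax}}_rc_i\le C\,\Gamma r^{-\gamma}\qquad(r\ge s).
\end{equation}
If $i=I$, this contains \eqref{equpper}.

If $i<I$, apply Lemma \ref{lemCS} with $u=k_i\delta_z+\alpha b_e$ and $v=k_i\delta_z$. Since $f(u)\le1$,
\[
\mu_i\,D(k_i\delta_z+\alpha b_e)\le c_i(z)+\sqrt{D(\alpha b_e)\,D(k_{i-1}\delta_z+\alpha b_e)} .
\]
As $\mu_i\ge\rho_i$, the bounds \eqref{eqmean} and \eqref{eqci} give $(\mathrm P_i)$. This completes the induction.
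\end{proof}

\subsection{The differential inequality}
\begin{proof}[Proof of Proposition \ref{propmain}]
Choose $\eta'$ with $\eta(\beta_0,\eps_0)<\eta'<4/p^2$, and put $\lambda=k^2\eta'$. Then
\[
0<\lambda<4^{1-I}\le2^{1-I},
\]
so we may fix $\gamma\in(\lambda,2^{1-I})$.

We first bound the left side of \eqref{equpper} from below. By Ginibre's inequality and Lemma \ref{lempower},
\[
c_I(z)=\tfrac12f(k\delta_0-k\delta_z)+\tfrac12f(k\delta_0+k\delta_z)-\mu^2\ge\tfrac12f(\delta_0-\delta_z)^{k^2}-\mu^2 .
\]
The function $G_{\beta_0,\eps_0}$ is strictly positive, so $G_{\beta_0,\eps_0}(n)\ge c(n+1)^{-\eta'}$ for all $n\ge0$. The correlations on the torus dominate those of the free box $\Lambda_{L/2-1}$ at $(\beta_0,\eps_0)$. Thus, for $L\ge L_1(s)$ and $n<s$, we have $f(\delta_0-\delta_{ne_1})\ge\frac12G_{\beta_0,\eps_0}(n)$. Therefore
\[
\Av^{\mathrm{ax}}_sc_I\ge c_1s^{-\lambda}-\mu^2 .
\]
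Together with Lemma \ref{lemdown}, this gives
\begin{equation}\label{eqODE}
\mu'\ge c_2\,\mu\,s^\gamma\big(c_1s^{-\lambda}-\mu^2\big)-s^{-10}\qquad\text{whenever }L\ge L_1(s).
\end{equation}

Let $\mu_0>0$ be a small constant. When $\mu(t)\le\mu_0$, choose $s$ to be the largest power of two with $c_1s^{-\lambda}\ge2\mu^2$. Then $s\ge2$, and $s$ is comparable to $\mu^{-2/\lambda}$.

Deleting all couplings except the field on $\cos(k\theta_0)$ shows that $\mu(t)$ is bounded below by a positive number depending only on $h$. So the scales $s$ that occur are bounded in terms of $h$. We can therefore take $L_0(h)$ so large that $s\le L$ and \eqref{eqODE} holds for all of them, as soon as $L\ge L_0(h)$.

Put $\kappa=2(\gamma-\lambda)/\lambda>0$. With our choice of $s$, the first term in \eqref{eqODE} is at least $c\mu^{1-\kappa}$. The second is at most $C\mu^{20}$ in absolute value, since $\lambda<1$. If $\mu_0$ is small enough, we conclude that
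\begin{equation}\label{eqgrow}
(\mu^\kappa)'\ge c_3\qquad\text{whenever }\mu(t)\le\mu_0 .
\end{equation}
Neither $\mu_0$ nor $c_3$ depends on $h$ or $L$. Since $\mu$ is nondecreasing and the time interval has length $1/j$,
\[
\mu(I/j)\ge\rho_I:=\min\{\mu_0,(c_3/j)^{1/\kappa}\}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm3}}
\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $N$ and $h$, and take $L\ge L_0(h)$ with $L>2N+2$. Fixing $\theta=0$ outside $\Lambda_N$ is the limit of adding a large field $\cos\theta_z$ there. By Ginibre's inequality, $\mu_i(1)$ is therefore at most the expectation of $\cos(k_i\theta_0)$ in $\Lambda_N$ with plus boundary condition, parameters $(\beta,\eps)$ and auxiliary fields $2h$. That expectation is thus at least $\rho_i$. Letting $h\downarrow0$ and then $N\to\infty$, we obtain
\begin{equation}\label{eqlimit}
m_{k_i}(\beta,\eps)\ge\rho_i\qquad(1\le i\le j).
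\end{equation}
The case $i=j$ gives $m_q>0$.

Rotating the plus state by $2\pi l/p$ produces a Gibbs state in which $e^{iq\theta_0}$ has expectation $e^{2\pi il/2^j}m_q$. These values are distinct for $0\le l<2^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We repeat the stage $I=1$ with $\eps_0=0$, now with all constants independent of $\eps\in(0,1]$. By the last sentence of Lemma \ref{lemneutral}, the bounds \eqref{eqmean} and \eqref{equpper} hold with $C\eps^{-1/2}$ in place of $C$. So \eqref{eqODE} holds with $c_2\sqrt\eps$ in place of $c_2$. With the same choice of $s$,
\[
\mu'\ge c\sqrt\eps\,\mu^{1-\kappa}-C\mu^{20}.
\]
If $\mu^\kappa\le\mu_0^\kappa\sqrt\eps$, the first term is at least $c\mu$, and it absorbs the second when $\mu_0$ is small. In this range, then, $(\mu^\kappa)'\ge c\sqrt\eps$. It follows that $\mu_1(1)\ge c\,\eps^{1/(2\kappa)}$. As in \eqref{eqlimit}, the same bound holds for $m_{p/2}(\beta,\eps)$.

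Finally, $1/(2\kappa)=\lambda/(4(\gamma-\lambda))$. We may take $\gamma$ arbitrarily close to $1$ and $\lambda$ arbitrarily close to $p^2\eta_0/4$, which gives the stated power.
\end{proof}

\section{The BKT phase}\label{secBKT}
\subsection{Strict monotonicity of the exponent}
For $p=4$, the value $\eta(\bk)=1/4$ is exactly the borderline case of Theorem \ref{thm1}. The next proposition moves us off the borderline.

\begin{proposition}\label{propstrict}
If $\beta>\beta_0$ and $\eta(\beta_0)<\infty$, then
\[
\eta(\beta)\le\eta(\beta_0)-\frac1{24}\Big(\frac1{\beta_0}-\frac1\beta\Big).
\]
\end{proposition}
\begin{proof}
Consider the pure XY model in the free box $\Lambda_N$, with $N>n$, at an inverse temperature $\tilde\beta\in[\beta_0,\beta]$. Take $a=\delta_0-\delta_{ne_1}$ in the definition of $D$. For any $b$, \eqref{eqform} gives
\[
(\sin a\sin b,\,2\cos a\cos b)=\langle\sin a\sin b\rangle,\qquad\|2\cos a\cos b\|^2=2D(b)+4f(a)f(b).
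\]
Cauchy--Schwarz then yields an inequality of Dunlop--Newman type \cite{DN75}:
\begin{equation}\label{eqDN}
\langle\sin a\sin b\rangle^2\le D(b)\big(D(b)+2f(a)\big).
\end{equation}

For $0\le l<n$, let $\Pi_l$ be the set of the $4(2l+1)$ edges $\{z,w\}$ with $z\in\Lambda_l$ and $w\notin\Lambda_l$. For these edges put $b_e=\delta_z-\delta_w$. Rotating all spins of $\Lambda_l$ by the same angle does not change the integral defining $\langle\sin a\rangle$. Differentiating in that angle gives
\[
f(a)=\tilde\beta\sum_{e\in\Pi_l}\langle\sin a\sin b_e\rangle .
\]
Let $Y_l=\sum_{e\in\Pi_l}D(b_e)/f(a)$. By Cauchy--Schwarz and \eqref{eqDN},
\[
\tilde\beta^{-2}\le4(2l+1)\,Y_l(Y_l+2).
\]
Hence $Y_l\ge\min\{1,(12\tilde\beta^2(2l+1))^{-1}\}$. The sets $\Pi_l$ are disjoint, so
\[
\frac{d}{d\tilde\beta}\log f(a)\ge\sum_{l<n}Y_l\ge\frac{\log n}{24\tilde\beta^2}-C,
\]
with $C$ depending only on $\beta_0$. Integrate from $\beta_0$ to $\beta$, let $N\to\infty$, divide by $\log n$, and let $n\to\infty$.
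\end{proof}

\subsection{Proofs of Corollary \ref{cor1} and Theorem \ref{thm2}}
\begin{proof}[Proof of Corollary \ref{cor1}]
Choose $\beta_1\in(\beta_0,\beta)$. By Proposition \ref{propstrict}, $\eta(\beta_1)<4/p^2$. Apply Theorem \ref{thm1} at the point $(\beta_1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $\eta(\bk)\le4/p^2$. For $p=2$ this follows from Theorem \ref{thmEL} in Appendix I, and for $p=4$ from Theorem \ref{thmO}. In both cases $q=1$, so Corollary \ref{cor1} gives $m_1(\beta,\eps)>0$ for all $\beta>\bk$ and $\eps>0$. In particular, $\beta_c(\eps)\le\bk$. Proposition \ref{prophigh} in Appendix II, with monotonicity in $\beta$, gives $\liminf_{\eps\downarrow0}\beta_c(\eps)\ge\bk$.
\end{proof}

\section*{Appendix I: Results quoted on the XY model}
\renewcommand*{\thetheorem}{\Alph{theorem}}
\setcounter{theorem}{0}
Here $\eps=0$. The following three results are needed only for Theorem \ref{thm2}.

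\begin{theorem}[Theorem 1 in \cite{EL23}]\label{thmEL}
There is $\bk\in(0,\infty)$ such that $\langle\cos(\theta_0-\theta_x)\rangle^f_{\beta,0}$ decays exponentially in $|x|$ when $\beta<\bk$, and is at least $1/(8|x|)$ for all $x\ne0$ when $\beta\ge\bk$.
\end{theorem}

Thus $\bk$ is the infimum of the $\beta$ at which the mass vanishes. This is the definition used in \cite{OAI26}.

\begin{theorem}[\cite{OAI26}]\label{thmO}
$G_{\bk,0}(n)=n^{-1/4+o(1)}$ as $n\to\infty$.
\end{theorem}

\begin{theorem}[Lieb--Rivasseau inequality \cite{Lie80,Riv80}; see also \cite{EL23}]\label{thmLR}
Consider the XY model on a finite graph $\mathcal G$. Let $\mathcal H$ be an induced subgraph containing $x$ but not $y$, and let $\partial\mathcal H$ be the set of its vertices that have a neighbor outside $\mathcal H$. Then
\[
\langle\cos(\theta_x-\theta_y)\rangle_{\mathcal G}\le\sum_{z\in\partial\mathcal H}\langle\cos(\theta_x-\theta_z)\rangle_{\mathcal H}\,\langle\cos(\theta_z-\theta_y)\rangle_{\mathcal G}.
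\]
\end{theorem}

\section*{Appendix II: Absence of magnetization above the BKT temperature}
The argument in this appendix is a finite-size criterion in the cluster representation studied by Chayes \cite{Cha98}. We use the standard properties of the FK representation of the Ising model \cite{Gri06}.

\begin{proposition}\label{prophigh}
Let $p$ be even and $\beta<\bk$. Then $m_1(\beta,\eps)=0$ for all sufficiently small $\eps$.
\end{proposition}
\begin{proof}
In a box $\Lambda$ with plus boundary condition, write
\[
\cos\theta_z=x_z\sigma_z,\qquad\sin\theta_z=y_z\tau_z,
\]
with $\sigma_z,\tau_z=\pm1$, $x_z\in[0,1]$ and $y_z=(1-x_z^2)^{1/2}$. Since $p$ is even, $\cos(p\theta_z)$ is a function of $x_z$. So the law of $x$ has density proportional to $Z^+_\Lambda(x)Z_\Lambda(y)$ with respect to a product measure. Here $Z^+_\Lambda(x)$ is the Ising partition function with couplings $\beta x_zx_w$ and plus boundary condition, where $x=1$ outside $\Lambda$. The factor $Z_\Lambda(y)$ is the one with couplings $\beta y_zy_w$ and free boundary condition. By Griffiths' inequalities, the mixed second derivatives of $\log Z_\Lambda^+$ in $x$ and of $\log Z_\Lambda$ in $y$ are nonnegative. Hence $x$ satisfies the FKG inequality.

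Given $x$, let $\omega$ be the wired FK configuration of the Ising model $\sigma$. Let $\pi_\Lambda(z)$ be the probability, averaged over $x$, that $z$ is connected to $\Lambda^c$ in $\omega$. The conditional probability given $x$ is increasing in $x$. By FKG,
\begin{equation}\label{eqpi}
E[x_0]\,\pi_\Lambda(0)\le\langle\cos\theta_0\rangle^+_\Lambda\le\pi_\Lambda(0).
\end{equation}

Let $S=z+\Lambda_n\subset\Lambda$, and let $\partial S$ be its outer vertex boundary. Condition on $x$ outside $S$ and on the edges of $\omega$ that do not meet $S$. The conditional density of $x|_S$ is proportional to $Z^\xi_S(x)Z_\Lambda(y)$. Here $Z_S^\xi$ is the Ising partition function on the edges meeting $S$, with the spins of $\partial S$ identified, or fixed to $+1$, according to the revealed connections. By Griffiths' inequalities, the ratios $Z^\xi_S(x)/Z^+_S(x|_S)$ and $Z_\Lambda(y)/Z_S(y|_S)$ are both decreasing in $x|_S$. By FKG, the conditional law of $x|_S$ is therefore dominated by its law in $S$ with plus boundary condition. For given $x|_S$, the connection probability is also largest for that boundary condition. So the conditional probability that $z$ is connected to $S^c$ is at most $\pi_{\Lambda_n}(0)$.

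If $z$ is connected to $\Lambda^c$, then it is connected to $S^c$, and some $v\in\partial S$ is connected to $\Lambda^c$ by edges not meeting $S$. Consequently,
\[
\pi_\Lambda(z)\le\pi_{\Lambda_n}(0)\sum_{v\in\partial S}\pi_\Lambda(v).
\]
Iterating this inequality and using \eqref{eqpi}, we get $m_1(\beta,\eps)=0$ whenever, for some $n$,
\begin{equation}\label{eqfinite}
4(2n+1)\,\pi_{\Lambda_n}(0)<1 .
\end{equation}

At $\eps=0$, the plus boundary condition amounts to identifying $\Lambda_n^c$ to a single vertex. Theorems \ref{thmLR} and \ref{thmEL} then show that $\langle\cos\theta_0\rangle^+_{\Lambda_n}$ decays exponentially in $n$. Also $E[x_0]\ge c(\beta)>0$, since the conditional density of $\theta_0$ given the other spins is bounded below. By \eqref{eqpi}, condition \eqref{eqfinite} holds for some $n$. For this $n$, the left side of \eqref{eqfinite} is continuous in $\eps$, so the condition persists for small $\eps$.
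\end{proof}

\begin{thebibliography}{99}
\bibitem{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez, The phase transition in a general class of Ising-type models is sharp, \emph{J. Stat. Phys.} 47 (1987).
\bibitem{Ber71} V. L. Berezinskii, Destruction of long-range order in one-dimensional and two-dimensional systems having a continuous symmetry group I, \emph{Sov. Phys. JETP} 32 (1971).
\bibitem{Cha98} L. Chayes, Discontinuity of the spin-wave stiffness for the two-dimensional XY model, \emph{Comm. Math. Phys.} 197 (1998).
\bibitem{DT16} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{DN75} F. Dunlop and C. M. Newman, Multicomponent field theories and classical rotators, \emph{Comm. Math. Phys.} 44 (1975).
\bibitem{EPS79} S. Elitzur, R. B. Pearson and J. Shigemitsu, Phase structure of discrete Abelian spin and gauge systems, \emph{Phys. Rev. D} 19 (1979).
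\bibitem{EL23} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{FL78} J. Fr\"ohlich and E. H. Lieb, Phase transitions in anisotropic lattice spin systems, \emph{Comm. Math. Phys.} 60 (1978).
\bibitem{FS81} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{Gin70} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970).
\bibitem{Gri06} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{JKKN77} J. V. Jos\'e, L. P. Kadanoff, S. Kirkpatrick and D. R. Nelson, Renormalization, vortices, and symmetry-breaking perturbations in the two-dimensional planar model, \emph{Phys. Rev. B} 16 (1977).
\bibitem{KT73} J. M. Kosterlitz and D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, \emph{J. Phys. C} 6 (1973).
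\bibitem{KPV76} H. Kunz, C.-E. Pfister and P.-A. Vuillermot, Inequalities for some classical spin vector models, \emph{J. Phys. A} 9 (1976).
\bibitem{Leb77} J. L. Lebowitz, Coexistence of phases in Ising ferromagnets, \emph{J. Stat. Phys.} 16 (1977).
\bibitem{LP81} J. L. Lebowitz and C.-E. Pfister, Surface tension and phase coexistence, \emph{Phys. Rev. Lett.} 46 (1981).
\bibitem{Lie80} E. H. Lieb, A refinement of Simon's correlation inequality, \emph{Comm. Math. Phys.} 77 (1980).
\bibitem{MW66} N. D. Mermin and H. Wagner, Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models, \emph{Phys. Rev. Lett.} 17 (1966).
\bibitem{MMP78} A. Messager, S. Miracle-Sol\'e and C.-E. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, \emph{Comm. Math. Phys.} 58 (1978).
\bibitem{OAI26} OpenAI, The critical correlation exponent of the planar XY model, preprint, September 2026, github.com/openai/math.
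\bibitem{OCN12} G. Ortiz, E. Cobanera and Z. Nussinov, Dualities and the phase diagram of the $p$-clock model, \emph{Nucl. Phys. B} 854 (2012).
\bibitem{PDD26} X. Pan, C. Ding and Y. Deng, Renormalization-group analysis of two-dimensional long-range XY models with $p$-fold anisotropy: the $\sigma=2$ boundary, arXiv:2611.29362.
\bibitem{RSD17} O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians on lattices, \emph{SIAM J. Discrete Math.} 31 (2017).
\bibitem{Riv80} V. Rivasseau, Lieb's correlation inequality for plane rotors, \emph{Comm. Math. Phys.} 77 (1980).
\end{thebibliography}
\end{document}
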